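# Minimax Model Selection for Gaussian Mixture Models with Arbitrary Covariance Matrices

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the statistical price of a component in a multivariate Gaussian mixture with unrestricted weights, means and covariance matrices. For $k\ge2$ components, dimension $d\ge 2$ and every sample size $n$, the minimax squared Hellinger risk is, up to absolute constants,
$$\min\Big\{1,\ \frac kn\Big[d^2\log\log\Big(16+\frac n{kd^2}\Big)+d\log\Big(16+\frac n{d^2}\Big)\Big]\Big\}.$$
One penalized rule attains this rate without knowing $k$ and satisfies an oracle inequality under every distribution. With high probability it does not overestimate the order, and for each fixed order it finds that order at the smallest possible separation, up to a constant factor. As a consequence, the number of observations needed to learn a Gaussian mixture to a fixed small accuracy in total variation is of exact order $kd^2+kd\log k$.

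## 1 Introduction

Gaussian mixtures are a standard tool for clustering and density estimation, and their use begins with a choice of the number of components. This choice is usually made by charging a price for each component against the quality of the fit. In dimension $d$ a component has $D_f=(d+1)(d+2)/2$ parameters. AIC charges $D_f$ and BIC charges $\frac12D_f\log n$. Since mixtures are not regular models, neither price has its usual justification.

One line of work asks which penalties are consistent when the truth is fixed and $n\to\infty$. Leroux (1992) and Keribin (2000) studied information criteria. Gassiat and van Handel (2013) removed the upper bound on the order for location mixtures and found the minimal order of the penalty. Huang, Peng and Zhang (2013), whose paper is our starting point, allowed component-specific covariance matrices and penalized the logarithms of the weights. Their consistency theorems concern a local maximizer, with bounded parameters, a known bound on the order and fixed dimension. Gassiat and Naulet (2026) give minimax results for the order of separated location mixtures. These results do not say how many observations are needed to find a general Gaussian component.

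A second line of work gives finite-sample risk bounds. Maugis and Michel (2011) obtained an oracle inequality for penalized likelihood over bounded parameter sets. Lecestre (2023) used the $\rho$-estimators of Baraud, Birgé and Sart (2017) to treat unbounded parameters. Ashtiani et al. (2020) proved that the sample complexity in total variation is $kd^2/\varepsilon^2$ up to logarithmic factors. Doss et al. (2023) found the exact rate $d/n$ for location mixtures with bounded means and fixed $k$. For general covariance matrices, the upper bounds known to us are $kd^2/n$ times logarithmic factors, and the lower bounds do not exceed $kd^2/n$. The difference between AIC and BIC lies inside this gap.

In this paper we close the gap in Hellinger distance, simultaneously in $k$, $d$ and $n$. The price of a component is not a multiple of its number of parameters. It has a term $d\log n$, caused by thin components, and a term $d^2\log\log n$, caused by changes of the covariance matrix in many directions at once. Both terms are necessary, and together they are sufficient. The main new step is a covering theorem for the Gaussian components whose density stays comparable to a given mixture on a substantial part of their mass (Lemma A.3).

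Section 2 defines the selection rule and Section 3 states its properties and the matching lower bounds. Section 4 describes the two least favorable examples, and Section 5 discusses what remains open. All proofs are in the Appendix.

## 2 Gaussian Mixture Model Selection

### 2.1 Penalized Criterion

Let $X_1,\dots,X_n$ be independent with an arbitrary distribution $P$ on $\mathbb R^d$. Let $\mathcal G_k$ be the set of mixtures of at most $k$ nondegenerate Gaussian densities. We write $h^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$ and $h(P,\mathcal G_k)=\inf_{g\in\mathcal G_k}h(P,g)$, with $h(P,\mathcal G_0)=\infty$. Put
$$m=16+\frac n{d^2},\qquad L=\log m,\qquad \ell_k=\log\Big(16+\frac n{kd^2}\Big),$$
$$\Delta_k=k\,(d^2\log\ell_k+dL).\tag{2.1}$$
The constant 16 only ensures that $\log\ell_k\ge1$. The sequence $\Delta_k$ increases and $\Delta_k/k$ decreases.

The likelihood is unbounded on $\mathcal G_2$, so we compare two densities through
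$$T(f,g)=\sum_{i=1}^n\frac{g(X_i)-f(X_i)}{g(X_i)+f(X_i)}.$$
This is close to half the log-likelihood ratio when $g/f$ is close to one. The use of a bounded antisymmetric statistic comes from Baraud, Birgé and Sart (2017), and this particular one appears in Suresh (2021).

Let $\mathcal F_j$ be the countable set of members of $\mathcal G_j$ with rational parameters and all weights larger than $1/m$. For an absolute constant $A$ specified in the Appendix, define
$$\Upsilon(f)=\sup_{j\ge1}\ \sup_{g\in\mathcal F_j}\{T(f,g)-A\Delta_j\}.$$

### 2.2 Selection of the Number of Components

In the spirit of Donoho (1988), we select the smallest order that the data do not reject:
$$\hat k=\min\{k:\ \Upsilon(f)\le A\Delta_k\ \text{for some } f\in\mathcal F_k\}.\tag{2.2}$$
Such a $k$ exists because $\Upsilon\le n$. Let $\hat f$ be the first $f\in\mathcal F_{\hat k}$, in a fixed enumeration, with $\Upsilon(f)\le A\Delta_{\hat k}$. The rule uses no bound on the order, the means or the eigenvalues.

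## 3 Theoretical Properties

Throughout, $C$ and $c$ are positive absolute constants whose values may change from line to line.

**Theorem 3.1.** *For all $n,d,k\ge1$ and every $P$, the following hold with probability at least $1-m^{-2d}$.*

*(a) $h^2(P,\hat f)\le C\{h^2(P,\mathcal G_k)+\Delta_k/n\}$.*

*(b) If $P\in\mathcal G_k$, then $\hat k\le k$. If also $h^2(P,\mathcal G_{k-1})>C\Delta_k/n$, then $\hat k=k$.*

**Theorem 3.2.** *For all $n\ge1$, $d\ge2$ and $k\ge2$,*
$$c\min\{1,\Delta_k/n\}\le\inf_{\tilde f}\sup_{f\in\mathcal G_k}\mathrm E_fh^2(f,\tilde f)\le C\min\{1,\Delta_k/n\},$$
*where the infimum is over all estimators. The upper bound is attained by $\hat f$.*

**Theorem 3.3.** *Let $d\ge2$, $k\ge2$ and $n\ge Ckd^2$. For every order estimator $\tilde k$ there are $f_0\in\mathcal G_{k-1}$ and $f_1\in\mathcal G_k$ such that*
$$h^2(f_1,\mathcal G_{k-1})\ge c\,\frac{d^2\log\ell_k+d\ell_k}{n}\quad\text{and}\quad \Pr\nolimits_{f_0}(\tilde k\ge k)+\Pr\nolimits_{f_1}(\tilde k<k)\ge\frac12 .$$

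**Corollary 3.4.** *Let $d,k\ge2$ and $0<\varepsilon\le c$. The smallest $n$ for which the minimax squared Hellinger risk over $\mathcal G_k$ is at most $\varepsilon^2$ is, up to absolute constants,*
$$\frac{kd}{\varepsilon^2}\Big\{d\log\log\frac1\varepsilon+\log\frac k\varepsilon\Big\}.$$
*The smallest $n$ for which the minimax total variation risk is at most $\varepsilon$ is $kd^2+kd\log k$, up to constants depending only on $\varepsilon$.*

**Remarks.** For each fixed $k$, Theorems 3.1(b) and 3.3 match in $n$ and $d$. The $k$th component can be found when its squared Hellinger contribution exceeds a multiple of $(d^2\log L+dL)/n$, and in general not below that level. When $n\ge d^3$, the BIC charge is larger than $d^2\log L+dL$ by a factor of order $\min\{d,\log n/\log\log n\}$, and the AIC charge is smaller by a factor of order $\log\log n+(\log n)/d$.

The rule is also strongly consistent. If a sequence in $\mathcal G_{k-1}$ converges to $P$, then along a subsequence each component either converges to a Gaussian density or becomes singular to $P$. By identifiability (Yakowitz and Spragins, 1968), a mixture of exact order $k$ is therefore at positive distance from $\mathcal G_{k-1}$. Since $m^{-2d}$ is summable in $n$, it follows that $\hat k\to k$ almost surely.

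## 4 Least Favorable Examples

Let $\phi_0$ be the $N(0,I)$ density. The explanations in this section are informal, and the calculations are in Lemmas A.6 and A.7.

### 4.1 Example I

Write $x=(x',x_d)$ with $x'\in\mathbb R^{d-1}$. For $a=(a_0,b)\in\mathbb R^d$ with $|a|\le1/10$ and $0<\sigma\le1/2$, let $\phi_a^\sigma$ be the Gaussian density under which
$$x'\sim N(0,I),\qquad x_d\mid x'\sim N(a_0+b^Tx',\sigma^2).\tag{4.1}$$
It lives near the slab $S_a=\{|x_d-a_0-b^Tx'|\le\sigma\}$, and there are about $\sigma^{-d}$ distinguishable slabs. With weight of order $\sigma$, this component is comparable to a background $\phi_0$ on its slab and contributes about $n\sigma$ observations. It stays hidden while $n\sigma\le cd\log(1/\sigma)$, which produces the term $dL$.

The scan cost is familiar from the detection of geometric objects (Arias-Castro, Donoho and Huo, 2005). Using $k$ slabs of width $1/k$ gives $kd\log k$, as for the VC dimension of unions of half-spaces (Csikós, Mustafa and Kupavskii, 2019).

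### 4.2 Example II

Let $W$ be a square matrix of size $d'=\lfloor d/2\rfloor$, and let $A_W=\begin{pmatrix}0&W\\W^T&0\end{pmatrix}$, padded with zeros when $d$ is odd. With $w'=w/(1-w)$, put
$$f_W=w\,N(0,I+A_W)+(1-w)\,N(0,I-w'A_W).\tag{4.2}$$
This mixture has the same mean and covariance matrix as $\phi_0$. There are about $s^{cd^2}$ distinguishable choices with $\|W\|_F^2\approx s$, and $s$ can be a power of $\ell_k$. This produces the term $d^2\log\ell_k$.

## 5 Conclusions and Discussions

We have found the minimax rate for Gaussian mixtures with arbitrary covariance matrices, together with a penalty that attains it and selects the order. Three limitations should be noted.

First, the rule (2.2) involves a global search and an unoptimized constant, and we make no claim of computational efficiency. It is a benchmark for fast procedures such as the modified EM algorithm of Huang, Peng and Zhang (2013). Second, the bounds for exact recovery of the order match for fixed $k$, but differ by a factor of at least $k$ when $k$ grows. Third, in total variation we have determined the dependence on $k$ and $d$ at fixed accuracy. The exact logarithmic dependence on $1/\varepsilon$ in that distance remains open.

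## Appendix: Proofs

For a Gaussian density $\phi$, let $\mathcal Q_\phi$ be the space of polynomials $q$ of degree at most two with $\int q\phi=0$, normed by $\|q\|^2=\int q^2\phi$. Its dimension is $D=d(d+3)/2\le2d^2$. In standardized coordinates $q=\alpha^Ty+y^TBy-\operatorname{tr}B$ and $\|q\|^2=|\alpha|^2+2\|B\|_F^2$. Diagonalizing $B$ gives
$$1\le\int e^q\phi\le e^{\|q\|^2}\qquad\text{if }\|q\|\le1/4.\tag{A.1}$$
In particular, every fixed $L^p(\phi)$ norm of $q$ is at most a constant times $\|q\|$.

The *affinity* of two densities is $\int\sqrt{fg}=1-h^2/2$. If $\Sigma$ has eigenvalues $e^{2t_i}$, the affinity of $N(\mu,\Sigma)$ and $\phi_0$ is
$$\exp\Big\{-\tfrac12\sum_i\log\cosh t_i-\tfrac14\mu^T(I+\Sigma)^{-1}\mu\Big\}.\tag{A.2}$$
Let $\psi(t)=(t-1)/(t+1)$. On $[0,\infty)$ we have $|\psi|\le1$, $|\psi'|\le2$ and $|\psi''|\le4$.

### A.1 Three lemmas

**Lemma A.1.** *Let $F_a(x)$ be a polynomial of degree at most $r$ in $a\in\mathbb R^p$ for each $x$, nonnegative for $a\in\mathcal A$. Put $V=p\log(2r)$. For $\xi>0$, with probability at least $1-e^{-\xi}$, every $u=\psi(F_a)$ with $a\in\mathcal A$ satisfies*
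$$\sum_i\{u(X_i)-\mathrm Eu\}\le\frac n{128}\,\mathrm Eu^2+C(V+\xi).$$

**Proof.** Fix $x_1,\dots,x_n$ and $R\ge1$, and regard each $u$ as a vector in $\mathbb R^n$. We first bound the packing numbers of $\{u:|u|\le R\}$.

Write $y_i=F_a(x_i)-1\ge-1$, so that $u_i=y_i/(2+y_i)$ and $(1+y_i^2)/2\le(2+y_i)^2\le5(1+y_i^2)$. Let $B_i$ be Bernoulli variables with mean $\lambda=1/(20R^2)$ and let $G_0,\dots,G_n$ be standard normal, all independent. Define the events $E_a=\{G_0+\sum_iB_iG_iy_i>0\}$.

Given $B$, the probability of $E_a\triangle E_{a'}$ is $\theta/\pi$, where $\theta$ is the angle between $(1,(B_iy_i)_i)$ and $(1,(B_iy_i')_i)$. By Lagrange's identity,
$$\sin^2\theta\ge\frac{\sum_iB_i(y_i-y_i')^2}{\prod_l(1+B_ly_l^2)(1+B_ly_l'^2)}.$$
If $|u|,|u'|\le R$, independence gives
$$\mathrm E\sin^2\theta\ge\lambda\sum_i\frac{(y_i-y_i')^2}{(1+y_i^2)(1+y_i'^2)}\Big[1-\lambda\sum_l\Big(\frac{y_l^2}{1+y_l^2}+\frac{y_l'^2}{1+y_l'^2}\Big)\Big]\ge\frac{|u-u'|^2}{640R^2}.$$
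The events $E_a$ are defined by the sign of a polynomial of degree at most $r$ in $p$ parameters, so their VC dimension is at most $CV$ (Goldberg and Jerrum, 1995). Such a class contains at most $(C/\alpha)^{CV}$ events whose symmetric differences all have probability at least $\alpha$ (Dudley, 1978). Hence a $\delta R$-separated subset of $\{|u|\le R\}$ has at most $(C/\delta)^{CV}$ elements. By the entropy integral, the Rademacher average of $\{|u|\le R\}$ is at most $CR\sqrt V$.

Now let $n\sigma^2\ge V$, and let $W$ be the expected Rademacher average of $\{u:\mathrm Eu^2\le\sigma^2\}$. Symmetrization and contraction give $\mathrm E\sup\sum_iu^2(X_i)\le n\sigma^2+8W$. Thus $W\le C\{V(1+n\sigma^2+8W)\}^{1/2}$, and so $W\le C\sigma\sqrt{nV}$. By Talagrand's inequality (Boucheron, Lugosi and Massart, 2013, Chapter 12), with probability at least $1-e^{-x}$ the supremum of the centered sum over this class is at most $C\{\sigma\sqrt{n(V+x)}+x\}$.

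Apply this with $n\sigma_l^2=2^l(V+\xi+1)$ and $x=\xi+l+1$ for $l\ge0$. The bound is then at most $n\sigma_l^2/256+C(V+\xi)$. For each $u$, use the least $l$ with $\mathrm Eu^2\le\sigma_l^2$. $\square$

A *block* is a set of Gaussian densities that, after one affine change of variables, all satisfy $|\mu|\le2$ and $2I\preceq\Sigma\preceq8I$.

**Lemma A.2.** *For $s\ge1$, the Gaussian densities having affinity at least $e^{-s}$ with a given one are covered by $\exp\{C(d^2+ds)\}$ blocks.*

**Proof.** Write $[\Sigma']=\{\Sigma:\Sigma'/2\preceq\Sigma\preceq2\Sigma'\}$. We first show that $\{\Sigma\preceq\Sigma_0:\det\Sigma\ge e^{-2S}\det\Sigma_0\}$ is covered by $9^{d^2}e^{dS}$ sets $[\Sigma']$.

Take $\Sigma_0=I$. Let $\mathcal B$ be the operator-norm unit ball of $d\times d$ matrices and $\mathcal N=I+\mathcal B/8$. Each set $\Sigma^{1/2}\mathcal N$ lies in $\frac98\mathcal B$ and has volume at least $e^{-dS}8^{-d^2}\operatorname{vol}\mathcal B$. So a maximal disjoint family $\Sigma_i^{1/2}\mathcal N$ has at most $9^{d^2}e^{dS}$ members. By maximality, every $\Sigma^{1/2}$ equals some $\Sigma_i^{1/2}M$, where the singular values of $M$ lie in $[7/9,9/7]$. Hence $\Sigma\in[\Sigma_i]$.

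Now let the given density be $\phi_0$. By (A.2), $\sum|t_i|\le S:=2s+d$ and $\mu^T(I+\Sigma)^{-1}\mu\le4s$. Let $\Sigma_-$ be $\Sigma$ with its eigenvalues truncated above at one. The first step places $\Sigma_-$ in one of $9^{d^2}e^{dS}$ sets $[\Sigma'']$. Then $\Sigma^{-1}\preceq2\Sigma''^{-1}$ and $\det\Sigma^{-1}\ge e^{-2S}4^{-d}\det(2\Sigma''^{-1})$. A second application, to $\Sigma^{-1}$, places $\Sigma$ in one of $\exp\{C(d^2+ds)\}$ sets $[\Sigma']$.

Given $\Sigma'$, we have $\mu^T(I+\Sigma')^{-1}\mu\le8s$ and $\det(I+\Sigma'^{-1})\le4^de^{2S}$. Comparing volumes, the means are covered by $(2\sqrt{8s}+1)^d2^de^{S}$ ellipsoids $\{|\Sigma'^{-1/2}(\mu-\mu')|\le1\}$. The change of variables is $x\mapsto2\Sigma'^{-1/2}(x-\mu')$. $\square$

Fix $f\in\bigcup_k\mathcal F_k$ and $\ell\in[\log16,L]$. For a function $\gamma\ge0$, put
$$I(\gamma)=\int f\min\{1,(\gamma/f)^2\},\qquad J(\gamma)=\int_{\{\gamma>4f\}}\gamma .$$
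A *component* is a function $\gamma=w\phi$ with $\phi$ Gaussian and $1/m<w\le1$. We call it *$K$-resonant* if
$$K\,I(\gamma)>J(\gamma)+we^{-\ell}.$$
The *cell* with Gaussian center $\phi_*$ and radius $\delta$ is the set of densities proportional to $e^q\phi_*$ with $q\in\mathcal Q_{\phi_*}$ and $\|q\|\le\delta$.

**Lemma A.3.** *Let $K\ge2$ and $0<\delta\le1/4$. The densities $\phi$ for which some $w\phi$ is $K$-resonant are covered by $\exp[C\{d^2\log(K\ell/\delta)+dL\}]$ cells of radius $\delta$.*

**Proof.** Since $\min(1,x^2)\le\sqrt x$, resonance implies $we^{-\ell}/K<\sqrt w\int\sqrt{\phi f}$. As $f$ has fewer than $m$ components, $\phi$ has affinity at least $m^{-3}/K$ with one of them. By Lemma A.2, it suffices to treat each of $\exp[C\{d^2+d(L+\log K)\}]$ blocks. Resonance and cells are affine invariant, so we take the block in standard position. Put
$$N=\lceil2\ell\rceil,\quad\Omega=\frac1{48KN^2},\quad\eta=\frac{e^{-\ell}}{72KN^2},\quad R=\frac{\sqrt{8\log(2/\eta^2)}}\Omega .$$
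Let $w_i\phi_i$, $i\le M$, be $K$-resonant components in the block with $\|\Sigma_i^{-1}-\Sigma_j^{-1}\|_F\ge R$ for $i\ne j$. We claim that $M<2\cdot5^d/\eta^2$.

The claim implies the lemma. If the family is maximal, every resonant density in the block has $\Sigma^{-1}$ within $R$ of some $\Sigma_i^{-1}$. Two densities in the block whose parameters $(\mu,\Sigma^{-1})$ are within $c\delta$ lie in a cell of radius $\delta$ centered at either of them. So $M(CR/\delta)^D$ cells suffice for the block, and $R\le(K\ell)^C$.

Suppose the claim fails. Let $U$ be uniform on $\{1,\dots,M\}$, let $X\sim\phi_U$, and put $Z=\log\{w_U\phi_U(X)/f(X)\}$. Dividing the resonance inequalities by $w_i$ and averaging gives
$$K\,\mathrm Ee^{-|Z|}>\Pr(Z>\log4)+e^{-\ell}.\tag{A.3}$$
We show that the law of $Z$ is too smooth for this to hold.

Write $X=z+y$, where $z\mid U\sim N(\mu_U,\Sigma_U-I)$ and $y\sim N(0,I)$ is independent of $(U,z)$. Let $U'$ be a conditionally independent copy of $U$ given $z$, also independent of $y$. Averaging over $U$ given $(z,y)$ and applying the Cauchy–Schwarz inequality removes $f$:
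$$|\mathrm Ee^{i\omega Z}|^2\le\mathrm E\Big\{\frac{w_U\phi_U(z+y)}{w_{U'}\phi_{U'}(z+y)}\Big\}^{i\omega}\le\mathrm E\det\{I+\omega^2(\Sigma_U^{-1}-\Sigma_{U'}^{-1})^2\}^{-1/4}.$$
The second inequality is Gaussian integration over $y$. Since $\|\Sigma_U^{-1}-\Sigma_{U'}^{-1}\|_{op}\le1$, for $U\ne U'$ and $|\omega|\ge\Omega$ the last integrand is at most $e^{-\Omega^2R^2/8}=\eta^2/2$.

Every conditional density of $z$ is bounded by $(2\pi)^{-d/2}e^{2/7-|z|^2/28}$, whose integral is at most $5^d$. Hence
$$\Pr(U=U')\le\mathrm E\max_i\Pr(U=i\mid z)\le5^d/M\le\eta^2/2 .$$
It follows that $|\mathrm Ee^{i\omega Z}|\le\eta$ for $|\omega|\ge\Omega$.

Let $G(t)=\mathrm E(1+e^{t-Z})^{-1}$ and $p=-G'$. Then $p(0)\ge\frac14\mathrm Ee^{-|Z|}$ and $G(0)\le\Pr(Z>\log4)+4\mathrm Ee^{-|Z|}$. So (A.3) gives
$$G(0)+e^{-\ell}<12K\,p(0).\tag{A.4}$$
The Fourier transform of $p$ is $\mathrm Ee^{i\omega Z}\cdot\pi\omega/\sinh(\pi\omega)$. Splitting the inversion integral at $|\omega|=\Omega$, we get $p=p_1+p_2$ with $|p_2|\le\eta$ and $|p_1^{(j)}|\le\Omega^{j+1}$ for all $j\ge0$.

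Let $Q$ be the Taylor polynomial of degree $N$ at zero of $t\mapsto G(0)-\int_0^tp_1$. Since $0\le G(t)\le G(0)$ for $t\ge0$, and $1/(N+1)!\le e^{-\ell}$,
$$|Q|\le G(0)+\eta/\Omega+e^{-\ell}\quad\text{on }[0,1/\Omega].$$
Markov's inequality for polynomials states that $|Q'|\le2N^2\Omega\sup|Q|$ on this interval. As $Q'(0)=-p_1(0)$, we obtain
$$12Kp(0)\le24KN^2\Omega\{G(0)+e^{-\ell}\}+36KN^2\eta\le G(0)+e^{-\ell}.$$
This contradicts (A.4). $\square$

### A.2 The upper bound

**Proposition A.4.** *There is an absolute constant $C_1$ with the following property. For every $P$ and $f\in\bigcup_k\mathcal F_k$, with probability at least $1-m^{-2d}$,*
$$T(f,g)\le C_1nh^2(P,f)-\tfrac18nh^2(f,g)+C_1\Delta_j\qquad\text{for all }j\text{ and all }g\in\mathcal F_j.$$

**Proof.** Put $\xi=5dL$ and $h_0=h(P,f)$. It suffices to treat, for each $j<m$, the mixtures $g=\sum_{l\le j}\gamma_l$ with exactly $j$ components. Write $\ell=\ell_j$ and $v=\Delta_j/j$, so that $ne^{-\ell}\le\Delta_j$ and $\xi\le5v$. Let
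$$u=\psi(g/f),\qquad H=\int\frac{(g-f)^2}{g+f}\ge h^2(f,g).$$
A large power of two $K_0$ will be fixed at the end. Constants $C$ do not depend on $K_0$, and constants $C_*$ may.

*Step 1: misspecification.* Let $\mathcal X_0$ be the set where the density of the absolutely continuous part of $P$ is at most $4f$, with a null set carrying the singular part removed. Then $P(\mathcal X_0^c)\le4h_0^2$. With probability at least $1-e^{-\xi}$, at most $8nh_0^2+\xi$ observations fall outside $\mathcal X_0$.

For a function $\beta$, write $S(\beta)=\sum_{X_i\in\mathcal X_0}\beta(X_i)$ and $P_0\beta=\int_{\mathcal X_0}\beta\,dP$. The density $p_0$ of $P_0$ satisfies $p_0\le4f$ and $\int(\sqrt{p_0}-\sqrt f)^2\le2h_0^2$. Also $\int uf=-H/2$ and $\int u^2f\le H$. Therefore
$$P_0u\le-H/2+3h_0\sqrt{2H}\le-H/4+18h_0^2,\qquad P_0u^2\le4H.\tag{A.5}$$
Since $(g-f)^2/(g+f)\ge9g/20$ where $g>4f$, we also have
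$$\sum_lJ(\gamma_l)\le3H.\tag{A.6}$$

*Step 2: levels.* The *level* of a component $\gamma=w\phi$ is the least power of two $K\ge K_0$ for which it is $K$-resonant. The level is finite because $I(\gamma)>0$. If $K>K_0$, then
$$I(\gamma)\le2\{J(\gamma)+we^{-\ell}\}/K.\tag{A.7}$$
Put $\delta_K=1/\{8(\ell+\log K+2)\}$. Lemma A.3 provides a set $\mathcal C_K$ of centers of cells of radius $\delta_K$, with $\log|\mathcal C_K|\le Cv\log K$. Choose an absolute constant $C_2$ with
$$\sum_{K=2,4,8,\dots}3(L+1)\,|\mathcal C_K|\,e^{-C_2v\log K}\le\tfrac12.\tag{A.8}$$
By (A.1), a component of level $K$ has the form $\gamma=w_*\phi_*e^q$, with $\phi_*\in\mathcal C_K$, $\|q\|\le\delta_K$ and $we^{-1/16}\le w_*\le w$. Round $w$ up to $\bar w\in\{e^{-i}:0\le i\le L\}$. Then $\gamma\le\bar w\phi_*e^q\le3\gamma$.

Put $\kappa=K^{-1/4}$ if $K>K_0$ and $\kappa=1$ if $K=K_0$. With $r=2\lceil\ell\rceil$, define
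$$\beta^0_q=\min\Big\{1,\frac{(\bar w\phi_*e^q)^2}{\kappa f^2}\Big\},\qquad\beta_q^\pm=\min\Big\{1,\frac{2^{-r}\bar w\phi_*e^{\pm3q}}{\kappa f}\Big\}.$$

*Step 3: a counting inequality.* Let $\lambda=\frac14\log K$ for type $0$ and $\lambda=1$ for types $\pm$. With probability at least $1-e^{-\xi}$, for all $K,\phi_*,\bar w$, all three types and all $\|q\|\le\delta_K$,
$$S(\beta_q)\le\frac2\lambda\Big\{4ne^\lambda\sup_{\|q'\|\le\delta_K}\int f\beta_{q+q'}+Cv\log K\Big\}.\tag{A.9}$$
We prove this by a PAC-Bayesian perturbation argument, as in Langford and Shawe-Taylor (2002). The variable $Y(q)=\exp\{\lambda S(\beta_q)-4ne^\lambda\int f\beta_q\}$ has mean at most one. By Markov's inequality and (A.8), outside an event of probability $e^{-\xi}$ all the averages of $Y$ over the balls $\{\|q\|\le2\delta_K\}$ are at most $\exp(\xi+C_2v\log K)$.

The average over $q+\{\|q'\|\le\delta_K\}$ is then at most $2^D$ times this bound. Jensen's inequality bounds the average of $\log Y(q+q')$. Finally, at each $x$ one of $\beta_{q+q'}$ and $\beta_{q-q'}$ is at least $\beta_q$, so $\beta_q$ is at most twice the average of $\beta_{q+q'}$. This proves (A.9).

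We now bound the integrals. Let $\tau=1/(8\delta_K)$ and $\|q'\|\le\delta_K$. By (A.1),
$$I(\gamma e^{q'})\le e^2I(\gamma)+\int_{\{q'>1\}}\gamma e^{q'}\le e^2I(\gamma)+we^{1-\tau}\int\phi_*e^{q+\tau q'}\le e^2I(\gamma)+\frac{we^{-\ell}}K .$$
For $K>K_0$, (A.7) then gives $\int f\beta^0_{q+q'}\le CK^{-3/4}\{J(\gamma)+we^{-\ell}\}$. For every $K$, (A.1) gives $\int f\beta^\pm_{q+q'}\le3we^{-\ell}/\kappa$. With (A.9), we obtain
$$S(\beta^0_q)+n\int f\beta_q^0\le CnK^{-1/2}\{J(\gamma)+we^{-\ell}\}+Cv\qquad(K>K_0),$$
$$\kappa\Big\{S(\beta^\pm_q)+n\int f\beta_q^\pm\Big\}\le Cnwe^{-\ell}+Cv\,\kappa\log K .$$
Note that $\kappa\log K\le C_*$. Attach the index $l$ to the quantities belonging to $\gamma_l$, and put
$$\mathcal E=\sum_{l:\,K_l>K_0}\beta^0_l+\sum_l\kappa_l(\beta_l^++\beta_l^-).$$
Summing over $l$ and using (A.6),
$$S(\mathcal E)+nP_0\mathcal E\le CK_0^{-1/2}nH+C_*\Delta_j.\tag{A.10}$$

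*Step 4: thinning and truncation.* We use Maurey's random sparsification (Pisier, 1981). Let $B_l$ be independent Bernoulli variables with means $\kappa_l$, and let $\mathrm E_B$ denote expectation over them. Let $e_r(z)=\sum_{i\le r}z^i/i!$, which is positive because $r$ is even. Define
$$g'=\sum_l\frac{B_l}{\kappa_l}\gamma_l,\qquad\tilde g=\sum_l\frac{B_l}{\kappa_l}\,w_{*l}\,\phi_{*l}\,e_r(q_l),$$
and put $u'=\psi(g'/f)$ and $\tilde u=\psi(\tilde g/f)$.

We have $\mathrm E_Bg'=g$. At points where $\sum_{K_l>K_0}\beta_l^0<1$, this sum bounds the variance of $g'/f$. Taylor's formula then gives $|\mathrm E_Bu'-u|+\mathrm E_B(u'-u)^2\le C\mathcal E$. At all other points the same bound is trivial.

Next, $|e^z-e_r(z)|\le2^{-r}e^{3|z|}$, so $|\tilde u-u'|\le2\sum_lB_l(\beta_l^++\beta_l^-)$. Hence, pointwise,
$$|\mathrm E_B\tilde u-u|\le C\mathcal E,\qquad\mathrm E_B\tilde u^2\le2u^2+C\mathcal E.\tag{A.11}$$

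*Step 5: conclusion.* Fix a list of at most $j$ pairs $(K,\phi_*)$ with $\phi_*\in\mathcal C_K$. Consider the functions $\sum a\,\phi_*e_r(q)/f$, summed over the list, with free coefficients $a\ge0$ and $q\in\mathcal Q_{\phi_*}$. Set them equal to one off $\mathcal X_0$. They are polynomials of degree at most $r+1$ in at most $j(D+1)$ parameters, so Lemma A.1 applies with $V\le C\Delta_j$.

Apply it with $\xi$ increased by $C_2v\sum\log K$. By (A.8), the total failure probability over all lists is at most $2e^{-\xi}$. Outside this event, for every $g$ and every value of $B$,
$$S(\tilde u)\le nP_0\tilde u+\frac n{128}P_0\tilde u^2+C\Delta_j+Cv\sum_lB_l\log K_l .$$
Take $\mathrm E_B$ and use (A.11), (A.10) and (A.5):
$$S(u)\le-\frac{nH}4+18nh_0^2+\frac{nH}{16}+CK_0^{-1/2}nH+C_*\Delta_j .$$
Fix $K_0$ so that $CK_0^{-1/2}\le1/16$, and add the observations outside $\mathcal X_0$. The total failure probability over $j<m$ is at most $4me^{-\xi}\le m^{-2d}$. $\square$

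**Proof of Theorem 3.1.** Take $A=8C_1$. In a member of $\mathcal G_k$, transferring all weights of at most $1/m$ to the heaviest component changes the density by at most $2k/m$ in $L^1$. So there is $f\in\mathcal F_k$ with $h(P,f)\le h(P,\mathcal G_k)+2\sqrt{k/m}$. This gives
$$nh^2(P,f)\le2nh^2(P,\mathcal G_k)+8\Delta_k .$$
On the event of Proposition A.4,
$$\Upsilon(f)\le C_1nh^2(P,f)\le2C_1nh^2(P,\mathcal G_k)+A\Delta_k .$$
If $P\in\mathcal G_k$, this shows that $\hat k\le k$. In general, $\hat k$ is at most the least $k'\ge k$ for which $A\Delta_{k'}$ is at least the right side. Since $\Delta_{j+1}\le2\Delta_j$, we get $\Delta_{\hat k}\le2\{\Delta_k+nh^2(P,\mathcal G_k)\}$.

By antisymmetry, $-T(f,\hat f)=T(\hat f,f)\le\Upsilon(\hat f)+A\Delta_k\le A\Delta_{\hat k}+A\Delta_k$. Proposition A.4 with $g=\hat f$ now yields
$$\tfrac18nh^2(f,\hat f)\le C_1nh^2(P,f)+(A+C_1)\Delta_{\hat k}+A\Delta_k,$$
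which proves (a). The second statement in (b) follows from (a), because $\hat f\in\mathcal G_{\hat k}$. $\square$

### A.3 The lower bounds

In this subsection, $\|\cdot\|_p$ and $\langle\cdot,\cdot\rangle$ refer to $L^p(\phi_0)$. We start with an estimate for Example I:
$$\int\frac{\phi^\sigma_a\phi^\sigma_{a'}}{\phi_0}\le\frac C{\sigma+|a-a'|}.\tag{A.12}$$
To prove it, let $\nu,\nu'$ be the two conditional means in (4.1). Integration over $x_d$ gives at most $Ce^{(\nu+\nu')^2/4}$ times the $N(0,2\sigma^2)$ density at $\nu-\nu'$. As $|a|,|a'|\le1/10$, the exponential factor times the density of $x'$ is at most $C$ times a centered Gaussian density with covariance between $I$ and $2I$.

The integral is thus at most $C$ times the density at zero of $N(a_0-a_0',s^2)$, for some $s^2\ge|b-b'|^2+2\sigma^2$. That density is at most $C/(|a_0-a_0'|+s)$, which proves (A.12).

On $S_a$ we have $\phi_a^\sigma/\phi_0\ge1/(2\sigma)$. Consequently
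$$\phi_{a'}^\sigma(S_a)\le\frac{C\sigma}{|a-a'|},\qquad\phi_a^\sigma(S_a)\ge0.68,\qquad\phi_0(S_a)\le0.8\sigma.\tag{A.13}$$

**Lemma A.5.** *Let $f=\phi_0(1+u)$ be a density with $\|u\|_2\le c$ and $|\int qf|\le\eta\|q\|$ for all $q\in\mathcal Q_{\phi_0}$. Then $h(f,\phi_0)\le C\{h(f,\mathcal G_1)+\eta\}$.*

**Proof.** It suffices to consider $g=N(\mu,\Sigma)$ with $h(f,g)\le h(f,\phi_0)\le c$. By (A.2), $|\mu|+\|\Sigma-I\|_F$ is then small and comparable to $h(g,\phi_0)$. It is also comparable to $\sup_{\|q\|=1}\int qg$. For $\|q\|=1$ we have $\int q^2g\le C$ and $\int q^2f\le1+\|u\|_2\|q\|_4^2\le C$. The Cauchy–Schwarz inequality gives $\int qg\le\eta+Ch(f,g)$, and the triangle inequality finishes the proof. $\square$

**Lemma A.6.** *Let $d\ge2$, let $N>0$ be real, and suppose that $\ell=\log(N/d^2)$ exceeds a large absolute constant. There is a prior on a tight family of densities $f=\phi_0(1+u)\in\mathcal G_2$ such that independent draws satisfy $\mathrm Ee^{N\langle u,u'\rangle}\le2$, and every member satisfies*
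$$h^2(f,\mathcal G_1)\ge c\,(d^2\log\ell+d\ell)/N.$$

**Proof.** We obtain the term $d\ell$ when $\ell\ge d$, and the term $d^2\log\ell$ when $\ell\le d^2$. The larger of the two terms is always covered. Let $c_0$ be a small absolute constant.

*The case $\ell\ge d$.* Put $\sigma=c_0d\ell/N\le e^{-\ell/2}$ and $f=(1-4\sigma)\phi_0+4\sigma\phi_a^\sigma$, with $a$ uniform on $\{|a|\le1/10\}$. By (A.12),
$$N\langle u,u'\rangle\le Cc_0\,d\ell\,\frac\sigma{\sigma+|a-a'|}.$$
This is at most $1/4$ when $|a-a'|\ge\sqrt\sigma$. Hence
$$\mathrm Ee^{N\langle u,u'\rangle}\le e^{1/4}+(10e^{-\ell/4})^de^{Cc_0d\ell}\le2 .$$
Comparing the masses of $S_a$ in (A.13) gives $h^2(f,\phi_0)\ge\sigma/2$. Lemma A.5 applies with $\|u\|_2^2\le C\sigma$ and $\eta=C\sigma$, so $h^2(f,\mathcal G_1)\ge c\sigma$.

*The case $\ell\le d^2$.* Put $s=\ell^{1/8}\le d^{1/4}$ and $D'=d'^2$. Both $s$ and $d$ are large. Let $W=\sqrt s\,G/d'$, where $G$ is a standard Gaussian matrix conditioned on
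$$\|W\|_{op}^2\le9s/d',\qquad\big|\|W\|_F^2-s\big|\le1 .$$
This event has probability at least $1/2$. Use $f_W$ from (4.2), with $Nw'^2=c_0D'e^{-s}\log s$. In particular $w^2\le e^{-\ell}$.

Let $\zeta$ equal $1$ with probability $w$ and $-w'$ otherwise, and let $\vartheta$ be the product of two independent copies of $\zeta$. Then $\mathrm E\vartheta=0$, $\mathrm E\vartheta^2=w'^2$ and $|\vartheta|\le1$. The identity $\int N(0,I+B)N(0,I+B')/\phi_0=\det(I-BB')^{-1/2}$ gives
$$1+\langle u,u'\rangle=\mathrm E_\vartheta\det(I-\vartheta WW'^T)^{-1}.\tag{A.14}$$
Put $p_1=\operatorname{tr}(WW'^T)$ and $p_2=\frac12\operatorname{tr}\{(WW'^T)^2\}$. Since $|\operatorname{tr}\{(WW'^T)^j\}|\le2s(9s/d')^{j-1}$, the logarithm of the integrand in (A.14) is $\vartheta p_1+\vartheta^2p_2+O(|\vartheta|^3s^3/d^2)$, and $|p_2|\le Cs^2/d$.

Let $\chi(y)=e^y-1-y$ and $Y=|p_1|+Cs^2/d$. Using $\chi(|\vartheta|Y)\le\vartheta^2\chi(Y)$, we obtain
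$$N\langle u,u'\rangle\le c_0(Z_1+Z_2+C),\qquad Z_1=D'e^{-s}(\log s)\,p_2,\quad Z_2=D'e^{-s}(\log s)\,\chi(Y).$$
We show that $\mathrm Ee^{cZ_1}\le C$ and $\mathrm Ee^{cZ_2}\le C$. The Cauchy–Schwarz and Jensen inequalities then give $\mathrm Ee^{N\langle u,u'\rangle}\le2$ for small $c_0$. Fix $W$. Removing the conditioning on $W'$ costs a factor of at most two.

If $\sigma_i$ are the singular values of $W$, then $D'p_2$ has the law of $\frac s2\sum_{i,j}\sigma_i\sigma_jG_{ij}G_{ji}$. This Gaussian quadratic form has mean and standard deviation at most $2s^2$, so (A.1) handles $Z_1$.

For $Z_2$, let $\rho$ be the absolute cosine of the angle between $W$ and $W'$, so that $|p_1|\le(s+1)\rho$ on the conditioning event. If $\rho\le1/2$, the bound $\chi(Y)\le Y^2e^Y$ gives $Z_2\le C(1+D'\rho^2)$. If $\rho>1/2$, then
$$Z_2\le CD'(\log s)\,e^{-s(1-\rho)}\le CD'\Big\{1+\log\frac1{1-\rho}\Big\}.$$
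In both cases $Z_2\le C\{1-D'\log(1-\rho^2)\}$. Without conditioning, $\rho^2$ has the $\mathrm{Beta}(\frac12,\frac{D'-1}2)$ law, so $\mathrm E(1-\rho^2)^{-D'/4}\le C$. This handles $Z_2$.

It remains to bound the distance. With $W'=W$, the integrand in (A.14) is at least $e^{\vartheta\|W\|_F^2}$. Hence $\|u\|_2^2\ge w^2\chi(s-1)\ge cw^2e^s$.

For $|z|\le1$, put $R_z=N(0,I+zA_W)/\phi_0$. Then
$$\|R_z\|_8^8=\det(I+zA_W)^{-7/2}\det(I-7zA_W)^{-1/2}\le e^{Cs}.$$
Moreover, $\partial_z\log R_z$ is a quadratic polynomial with mean and standard deviation $O(s)$ under $\phi_0$. So $\|R_z-1\|_4\le|z|e^{Cs}$, and $\|u\|_4\le we^{Cs}$ because $u=\mathrm E_\zeta(R_\zeta-1)$.

Since $w^2\le e^{-s^8}$, the norm $\|u\|_2$ is small and $\|u\|_4^4\le\frac12\|u\|_2^2$. Therefore
$$h^2(f_W,\phi_0)\ge\tfrac16\int_{\{|u|\le1\}}u^2\phi_0\ge\tfrac1{12}\|u\|_2^2\ge c\,\frac{d^2\log\ell}N .$$
Lemma A.5 applies with $\eta=0$. $\square$

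**Lemma A.7.** *For $d\ge2$ and $k\ge17$, the minimax total variation risk over $\mathcal G_k$ is at least $c\min\{1,(kd\log k/n)^{1/2}\}$.*

**Proof.** Put $r=\lfloor\sqrt{k-1}\rfloor$ and $t=r^2$. In $\mathbb R^d$, take the $t$ balls of radius $1/(80r)$ centered at $(i,j,0,\dots,0)/(20r)$, $1\le i,j\le r$. In each ball choose $M=r^d$ points at mutual distance at least $1/(80t)$. For any point in one ball and any choice of one point from each other ball, the reciprocal distances sum to at most $320t$.

Consider vectors $\mathbf a=(a_1,\dots,a_t)$ with one chosen point from each ball. A greedy selection gives at least $M^t/(2^tM^{t/2})\ge M^{t/4}$ such vectors that differ pairwise in at least $t/2$ places. For $0<\theta\le1$ and $\sigma=c_0/t$, put
$$f_{\mathbf a}=(1-\theta)\phi_0+\frac\theta t\sum_l\phi^\sigma_{a_l}\in\mathcal G_k .$$
For two selected vectors, let $S$ be the union of the slabs $S_{a_l}$ with $a_l\ne a_l'$. By (A.13), for a small absolute $c_0$,
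$$f_{\mathbf a}(S)-f_{\mathbf a'}(S)\ge\frac\theta t\cdot\frac t2\,(0.68-400Ct\sigma)\ge\frac\theta4 .$$
By (A.12), the Kullback–Leibler divergence of $f_{\mathbf a}$ from $\phi_0$ is at most $C\theta^2t^{-2}(t/\sigma+t^2)\le C\theta^2$. Take $\theta=\min\{1,(ctd\log r/n)^{1/2}\}$. Then $n$ times the divergence is at most a quarter of the logarithm of the number of hypotheses. By Fano's inequality (Tsybakov, 2009), every rule for identifying $\mathbf a$ has average error probability at least $1/2$. The risk is therefore at least $\theta/16$. $\square$

**Proof of Theorem 3.2.** The upper bound follows from Theorem 3.1(a), since $h^2\le2$ and $m^{-2d}\le d^2/n$.

For the lower bound, put $t=\lfloor k/2\rfloor$ and $N=n/t$, and assume first that $N/d^2$ is large. Let $\varrho$ be the lower bound on $h^2(f,\mathcal G_1)$ in Lemma A.6. Choose $f_1,\dots,f_t$ independently, each equal to $\phi_0$ with probability $1/2$ and otherwise drawn from the prior of that lemma. For points $x_1,\dots,x_t$, let
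$$F=t^{-1}\sum_lf_l(\cdot-x_l)\in\mathcal G_k .$$
Consider also the labeled model in which $(l,x)$ has density $f_l(x)/t$. A labeled observation yields an observation $x+x_l$ from $F$. Conversely, map $x$ to $(l,x-x_l)$, where $x_l$ is the nearest of the $t$ points. As the points move apart, this turns $F$ into the labeled law up to a uniformly vanishing total variation error. Maps do not increase $h$, so it suffices to bound the risk in the labeled model.

There the loss is $\sum_l\int(\tilde f_l^{1/2}-(f_l/t)^{1/2})^2$, where $\tilde f_l$ is the part of the estimate with label $l$. Declare $f_l=\phi_0$ when $\int(\tilde f_l^{1/2}-(\phi_0/t)^{1/2})^2<\varrho/(4t)$. A wrong declaration forces the $l$th term of the loss to be at least $\varrho/(4t)$.

Given the other densities, the likelihood ratio between the two hypotheses on $f_l$ has second moment
$$\mathrm E(1+\langle u,u'\rangle/t)^n\le\mathrm Ee^{N\langle u,u'\rangle}\le2.\tag{A.15}$$
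Their total variation distance is thus at most $1/2$, and each declaration is wrong with probability at least $1/4$. The risk is at least $\varrho/16$.

The minimax risk is nonincreasing in $n$, so it is bounded below by a constant when $N/d^2$ is bounded. In all cases it is therefore at least $c\min\{1,k(d^2\log\ell_k+d\ell_k)/n\}$. Since $h$ dominates total variation, Lemma A.7 gives the further bound $c\min\{1,kd\log k/n\}$ for $k\ge17$. For smaller $k$ this bound follows from the previous one. Finally, $L\le\ell_k+\log k$. $\square$

**Proof of Theorem 3.3.** Use the same construction with $t=k-1$ and $N=n/t$. Under the null hypothesis all $t$ densities equal $\phi_0$. Under the alternative the first is replaced by a draw $f$ from the prior of Lemma A.6. By (A.15), the two error probabilities of any test sum to at least $1/2$, even if the labels are observed. It remains to bound $h(F,\mathcal G_t)$ under the alternative.

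As the points $x_l$ move apart, every Gaussian density has affinity $o(1)$ with all but at most one of the $t$ translated densities, uniformly. Indeed, by tightness it would otherwise give non-negligible mass to two distant balls of fixed radius. Its variance in the direction joining them would then be large, which makes both masses small.

Given $g\in\mathcal G_t$, assign each of its components to the translated density with which it has the largest affinity. If some translated density receives none, then $\int\sqrt{Fg}\le\sqrt{1-1/t}+o(1)$. Otherwise each receives exactly one. The one assigned to $f$ has affinity at most $1-\varrho/2$ with it, and the Cauchy–Schwarz inequality gives $\int\sqrt{Fg}\le\sqrt{1-\varrho/(2t)}+o(1)$. In both cases $h^2(F,g)\ge\varrho/(2t)-o(1)$. Since $\log(N/d^2)\ge\ell_k/2$, taking the points far enough apart proves the theorem. $\square$

**Proof of Corollary 3.4.** With $x=n/(kd^2)$,
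$$\frac{\Delta_k}n=\frac{\log\log(16+x)+d^{-1}\log(16+kx)}x .$$
If this is at most $C\varepsilon^2$, then $x\ge c/\varepsilon^2$. Substituting this into the numerator gives $x\ge cx_\varepsilon$, where
$$x_\varepsilon=\varepsilon^{-2}\{\log\log(1/\varepsilon)+d^{-1}\log(k/\varepsilon)\}.$$
Conversely, at $x=Bx_\varepsilon$ with $B\ge2$, the ratio is at most $C\varepsilon^2(\log B)/B$. The first statement now follows from Theorem 3.2. The second follows from the first and the inequalities $h^2/2\le\mathrm{TV}\le h$. $\square$
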